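\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\renewcommand{\H}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}

\title[The optimal H\"older exponent]{The optimal H\"older exponent for Pfaffian constraints and for homeomorphisms onto the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda$ be a one-form of rank $n\ge1$. We show that, locally and in every domain dimension, the equation $F^*\lambda=0$ admits $C^\alpha$-extensions and $C^\alpha$-approximations for all $\frac12<\alpha<\frac{n+1}{n+2}$. In dimension $n+1$ both statements fail for $\alpha=\frac{n+1}{n+2}$.

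For the Heisenberg groups we prove that a locally $\alpha$-H\"older homeomorphism $\R^{2n+1}\to\H_n$ exists if and only if $\alpha<\frac{n+1}{n+2}$. This solves Gromov's H\"older equivalence problem for $\H_n$, for every $n\ge1$ and including the endpoint.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the following problem of Gromov \cite[0.5.C, 0.5.D]{Gromov96}.

\begin{problem}\label{problem}
For which $\alpha$ is there a locally $\alpha$-H\"older homeomorphism $\R^{2n+1}\to\H_n$? For which $\alpha$ is there an $\alpha$-H\"older embedding $\B^k\to\H_n$, where $k>n$?
\end{problem}

The identity map has exponent $\frac12$. Gromov conjectured that this cannot be improved, and he proved \cite[3.1.A]{Gromov96} that $\alpha$ cannot exceed
\[
 \alpha_n:=\frac{n+1}{n+2}.
\]

We realize the Heisenberg group $\H=\H_n$ as $\R^n\times\R^n\times\R$ with the product
\[
 (x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+y\cdot x').
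\]
The contact form and the vector fields
\[
 \theta=dt-y\cdot dx,\qquad X_i=\partial_{x_i}+y_i\partial_t,\qquad Y_i=\partial_{y_i},\qquad Z=\partial_t
\]
are left-invariant, and the dilations $\delta_r(x,y,t)=(rx,ry,r^2t)$ are automorphisms. H\"older continuity of maps into $\H$ refers to the Carnot--Carath\'eodory distance $d_c$ of $\ker\theta$, for which the $X_i,Y_i$ are orthonormal. It satisfies
\begin{equation}\label{eq:ballbox}
 d_c\big((x,y,t),(x',y',t')\big)\asymp|x'-x|+|y'-y|+|t'-t-y\cdot(x'-x)|^{1/2}.
\end{equation}

Other proofs and stronger forms of Gromov's obstruction for $\alpha>\alpha_n$ are given in \cite{Zust15,BKP,HS,HMS}; see also \cite{LZ}. In the opposite direction, Wenger and Young \cite{WY} proved for all $\alpha<\frac23$ that $C^\alpha$-maps from subsets of $\R^2$ to $\H_1$ extend to $\R^2$, and they constructed proper $C^\alpha$-maps $\R^3\to\H_1$ of degree one. Their maps are not injective. Recently Schikorra \cite{S26} disproved the embedding version of Gromov's conjecture for $n\ge3$. Using Nash--Kuiper corrugations he constructed embeddings $\B^{n+1}\to\H_n$ with exponents above $\frac12$, all of them below $\frac47$. The appendix of \cite{S26} announces an approach to embeddings $\B^2\to\H_1$ with some $\alpha>\frac12$, described there as unverified. To our knowledge, no homeomorphism with exponent above $\frac12$ was known for any $n$.

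We show that Gromov's upper bound is the true threshold and that it is not attained.

\begin{theorem}\label{th:homeo}
Let $n\ge1$ and $0<\alpha<\alpha_n$. There is a homeomorphism $\Theta:\R^{2n+1}\to\H_n$ with $\Theta\in C^\alpha_{\loc}(\R^{2n+1},\H_n)$.
\end{theorem}

\begin{theorem}\label{th:critical}
Let $F:\overline{\B^{n+1}}\to\H_n$ be continuous and in $C^{\alpha_n}_{\loc}(\B^{n+1},\H_n)$. Then
\[
 \deg(G\circ F,\B^{n+1},\zeta)=0
\]
for every continuous $G:\H_n\to\R^{n+1}$ and every $\zeta\notin G(F(\partial\B^{n+1}))$. In particular, $F$ is not injective on $\partial\B^{n+1}$.
\end{theorem}

For $\alpha>\alpha_n$ the non-injectivity is due to \cite{HS}. Whether H\"older loops in $\H_1$ can be filled at the exponent $\frac23$ is listed as open in \cite[Section 1]{HMS}. Restricting maps to balls of dimension $k$ or $n+1$, we obtain the complete answer to Problem~\ref{problem}.

\begin{corollary}\label{co:answer}
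Let $n<k\le2n+1$ and $\alpha\in(0,1]$. A locally $\alpha$-H\"older homeomorphism $\R^{2n+1}\to\H_n$ exists if and only if $\alpha<\alpha_n$. The same is true for $\alpha$-H\"older embeddings $\B^k\to\H_n$.
\end{corollary}

\subsection*{Maps with a Pfaffian constraint}
As in \cite{S26}, a smooth one-form $\lambda$ on an open set $U\subset\R^N$ has \emph{rank $n$} if $\lambda\wedge(d\lambda)^n$ vanishes nowhere and $\lambda\wedge(d\lambda)^{n+1}\equiv0$. The equation $F^*\lambda=0$ is understood in the distributional sense, which is recalled in Section~\ref{s:prelim}.

The main results of \cite[Theorems 1.5 and 1.7]{S26} provide extensions and approximations on $\B^k$ for
\[
 \frac12<\alpha<\frac{s+1}{2s+1},\qquad s=\Big\lceil\frac{k+1}{n}\Big\rceil .
\]
For $k=n+1$ the upper limit is $\frac47$ if $n=1$ and $\frac35$ if $n\ge2$, and it tends to $\frac12$ as $k\to\infty$. We obtain a range that does not depend on $k$.

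\begin{theorem}\label{th:pfaff}
Let $\lambda$ have rank $n\ge1$ in $U$ and let $X_0\in U$. There is a neighborhood $V\Subset U$ of $X_0$ such that the following holds for all $k\ge2$ and all $\frac12<\alpha<\alpha_n$.
\begin{enumerate}
\item[(a)] Every $f\in C^\infty(\partial\B^k,V)$ with $f^*\lambda=0$ has an extension $F\in C^\alpha(\overline{\B^k},V)$ with $F^*\lambda=0$.
\item[(b)] Let $0<\beta<\frac12$. Every $F_0\in C^\infty(\overline{\B^k},V)$ is a $C^\beta$-limit of maps $F\in C^\alpha(\overline{\B^k},V)$ with $F^*\lambda=0$. These are topological embeddings if $F_0$ is one.
\end{enumerate}
For $k=n+1$ and $\alpha\ge\alpha_n$, both (a) and (b) are false.
\end{theorem}

Embeddings are obtained in \cite{S26} by keeping some of the contact coordinates fixed, at a cost in the exponent. We neither need nor prove that refinement.

\subsection*{Extension of H\"older maps into the Heisenberg group}
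For the target $\H_n$ we can allow arbitrary H\"older data on arbitrary sets. The case $n=1$, $k=2$, $\alpha<\frac23$ of the next result is contained in \cite[Theorem 1.1]{WY}.

\begin{theorem}\label{th:ext}
Let $k\ge1$ and $0<\alpha<\alpha_n$. For every $A\subset\R^k$, every $\alpha$-H\"older map $f:A\to\H_n$ has an extension $F:\R^k\to\H_n$ with $[F]_\alpha\le C(n,k,\alpha)[f]_\alpha$. If $k>n$ and $\alpha_n\le\alpha\le1$, there are $A$ and $f$ with no $\alpha$-H\"older extension.
\end{theorem}

\subsection*{The method}
Like Wenger and Young, we iterate rescaled copies of a single map $\Phi$. For a large $K$ we construct a diffeomorphism $\Phi$ of $\H$ at bounded distance from the identity such that, up to small powers of $K$,
\[
 |D\Phi|\lesssim K,\qquad|\Phi^*\theta|\lesssim K^{-n},
\]
and such that $\delta_{K^{n+1}}\circ\Phi$ is expanding. Then $\Theta$ is the conjugacy between this map and $\delta_{K^{n+1}}$, obtained by Shub's argument \cite{Shub}.

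The map $\Phi$ begins with $n$ pairs of sawtooth shears. The $j$-th pair turns $Z$ into a multiple of $Y_j$ and gains a factor $K$. This step is in the spirit of convex integration \cite{Gromov86} and of the compression theorem \cite{RS}. The shears fail where the sawteeth drop. We place the drops in thin neighborhoods of Legendrian discs and collapse these by contact flows, similar to those used in convex contact topology \cite{Giroux}. Expansion is lost if too many collapses overlap. We prevent this by dividing each collapse into many weak ones with nested supports, a device related to Ostrand's coverings \cite{Ostrand}.

For Theorem~\ref{th:critical} we start from the mollification estimates of \cite{HS,HMS}. At the critical exponent they give bounded pullbacks for the forms of Rumin's complex \cite{Rumin}. We then blow up twice. The model for this is the blow-up of sets of finite perimeter in \cite{FSSC}. Along the way we use the relation between intrinsic graphs and Burgers' equation \cite{ASV}, in its kinetic form \cite{LPT}.

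\subsection*{Outline}
Section~\ref{s:prelim} contains the preliminaries and Section~\ref{s:collapse} the collapse construction. Theorem~\ref{th:homeo} is proved in Section~\ref{s:homeo}, and Theorems~\ref{th:pfaff} and~\ref{th:ext} in Section~\ref{s:ext}. Section~\ref{s:critical}, which relies only on Section~\ref{s:prelim}, contains the proof of Theorem~\ref{th:critical}.

\subsection*{Notation}
$\B^k$ is the open unit ball of $\R^k$ and $[f]_\alpha$ is the H\"older seminorm. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\section{Preliminaries}\label{s:prelim}

\subsection{Norms at a given scale}
Decompose a tangent vector of $\H$ as $v=v^h+\theta(v)Z$ with $v^h\in\ker\theta$. For $r>0$ set
\[
 |v|_r:=r^{-1}|v^h|+r^{-2}|\theta(v)|,
\]
and let $d_r$ be the associated length metric. These norms are left-invariant, and $\delta_r$ maps $|\cdot|_1$ isometrically to $|\cdot|_r$. For $K\ge1$ we have
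\begin{equation}\label{eq:scales}
 K|v|_r\le|v|_{r/K}\le K^2|v|_r,\qquad r\,d_r\le d_c\lesssim r\,(1+d_r).
\end{equation}
The last inequality follows by cutting a curve into pieces of $d_r$-length at most one.

If a linear map $A$ between tangent spaces preserves $\ker\theta$, then its operator norm for $|\cdot|_r$ is the maximum of $\|A|_{\ker\theta}\|$ and $r|(AZ)^h|+|\theta(AZ)|$. Hence
\begin{equation}\label{eq:finer}
 \|A\|_{r'}\le\|A\|_r\qquad\text{for }r'\le r.
\end{equation}

Convex combinations of points of $\H$ are always taken in the coordinates $(x,y,t)$.

\begin{lemma}\label{la:average}
Let $g=\sum_i\psi_ig_i$, where the $g_i$ are maps into $\H$, $\psi_i\ge0$ and $\sum_i\psi_i=1$. Suppose that all $g_i(\xi)$ lie within $d_c$-distance $ar$ of a point $p$. Then, at $\xi$,
\[
 d_c(g,p)\le C(a)r,\qquad|Dg\,v|_r\le C(a)\sum_i\big(|D\psi_i\,v|+\psi_i|Dg_i\,v|_r\big).
\]
The same holds for integrals in place of sums.
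\end{lemma}

\begin{proof}
Left translations are affine and dilations are linear, so we may assume $p=0$ and $r=1$. On bounded sets $|\cdot|_1$ is comparable to the Euclidean norm, and the claim is the product rule.
\end{proof}

In particular, the mollifications $F_\eps$ of $F\in C^\alpha_{\loc}(\Omega,\H)$, $\Omega\subset\R^k$ open, satisfy locally
\begin{equation}\label{eq:moll}
 d_c(F_\eps,F)\lesssim\eps^\alpha,\qquad|DF_\eps|_{\eps^\alpha}\lesssim\eps^{-1}.
\end{equation}
Thus $|DF_\eps|\lesssim\eps^{\alpha-1}$ and $|F_\eps^*\theta|\lesssim\eps^{2\alpha-1}$, as in \cite{HMS}.

\subsection{Pfaffian forms and distributional pullbacks}
Let $\lambda$ have rank $n$ near $X_0$. By the Pfaff--Darboux theorem \cite[Chapter II, Theorem 3.1]{BCGGG} there are coordinates $(x,y,t,e)\in\H\times\R^{N-2n-1}$, centered at $X_0$, in which
\begin{equation}\label{eq:normal}
 \lambda=\psi\,\theta,\qquad\psi\ne0.
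\end{equation}
We fix a small open cube $V$ around $X_0$ in these coordinates. Maps into $V$ are written as $F=(F',F'')$, where $F'$ takes values in $\H$.

For $F\in C^\alpha_{\loc}(\Omega,V)$ with $\alpha>\frac12$, the pullback $F^*\lambda$ is the distributional limit of $F_\eps^*\lambda$, where the smooth maps $F_\eps$ converge to $F$ in $C^{\alpha'}_{\loc}$ for some $\alpha'>\frac12$. By Young's inequality \cite{Young} the limit exists and depends neither on the approximation nor on the coordinates; see \cite[Section 2.1]{S26}. For $\lambda=\theta$ the next lemma is in \cite{HMS}.

\begin{lemma}\label{la:horizontal}
Let $\alpha>\frac12$ and $F\in C^\alpha_{\loc}(\Omega,V)$. Then $F^*\lambda=0$ if and only if $F'\in C^\alpha_{\loc}(\Omega,\H)$.
\end{lemma}

\begin{proof}
If $F'\in C^\alpha_{\loc}(\Omega,\H)$, then $|F_\eps^*\lambda|\lesssim\eps^{2\alpha-1}$ by \eqref{eq:moll} and \eqref{eq:normal}.

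Conversely, let $F^*\lambda=0$. The Young integral of $\lambda$ along $F$ over a segment $[\xi,\xi']\subset\Omega$ depends continuously on the segment. Its averages over parallel translates of the segment are values of $F^*\lambda$ on test forms. So it vanishes, and Young's inequality gives
\[
 |\lambda_{F(\xi)}(F(\xi')-F(\xi))|\lesssim|\xi-\xi'|^{2\alpha}.
\]
Divide by $\psi(F(\xi))$ and use \eqref{eq:ballbox}.
\end{proof}

\section{The collapse construction}\label{s:collapse}

\subsection{Collapsing one box}
Given a \emph{center} $(x_0,t_0)\in\R^n\times\R$, we use the coordinates $(w,y,z)$ with
\[
 w=x-x_0,\qquad z=t-t_0-y\cdot w,\qquad\text{so that}\qquad\theta=dz+w\cdot dy.
\]
A \emph{box} is a set
\[
 P(D,r,r')=\{y\in D,\ |w|\le r,\ |z|\le r'\},
\]
where $D\subset\R^n$ is compact and $r,r'>0$.

\begin{lemma}\label{la:flow}
Let $P=P(D,r,r')$ and $P^+=P(D^+,r_+,r_+')$ have the same center, with $D\subset\operatorname{int}D^+$, $r<r_+$ and $r'<r'_+$. There is a smooth flow $\varphi_s$ that preserves $\ker\theta$, is supported in the interior of $P^+$, and has the following properties for all $s\ge0$.
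\begin{enumerate}
\item[(i)] $\varphi_s^*\theta=e^{-s}\theta$ at the points of $P$.
\item[(ii)] $\varphi_s$ changes $y$ by at most $r'_+/r$.
\item[(iii)] For a constant $C=C(P,P^+)$ and all tangent vectors $v$,
\[
 e^{-s-C(1+s)^{7/8}}|v|_1\le|D\varphi_s\,v|_1\le e^{C(1+s)^{7/8}}|v|_1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi=(\chi_1(y)\chi_2(|w|)\chi_3(z))^4$, where the $\chi_i$ are smooth with values in $[0,1]$ and $\chi_2$ is nonincreasing. Choose them so that $\chi=1$ near $P$ and $\chi$ is supported in the interior of $P^+$. Because of the fourth power,
\begin{equation}\label{eq:chi}
 |\nabla\chi|+|\nabla^2\chi|\lesssim\sqrt\chi .
\end{equation}
For any function $H$, the vector field $\dot y=H_w$, $\dot w=-H_y+H_zw$, $\dot z=H-w\cdot H_w$ has Lie derivative $H_z\theta$ on $\theta$. We take $H=-z\chi$. Since $w\cdot\chi_w=-|w||\chi_w|$, the equations are
\begin{equation}\label{eq:ode}
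 \dot y=-z\chi_w,\qquad\dot w=-\chi w+z(\chi_y-\chi_zw),\qquad\dot z=-z(\chi+|w||\chi_w|).
\end{equation}
On $P$ the flow is $(e^{-s}w,y,e^{-s}z)$ and $H_z=-1$, which gives (i). As $\chi_w=0$ for $|w|\le r$, we have $r|\dot y|\le-\frac{d}{ds}|z|$, which gives (ii).

For (iii) we may assume that $s\ge1$ and that the orbit lies in $P^+$. The equation for $z$ gives $\int_0^s\chi z^2\lesssim1$. By \eqref{eq:chi},
\[
 \tfrac12\tfrac{d}{ds}|w|^2\le-\chi|w|^2+C\sqrt\chi\,|z|,
\]
so $\int_0^s\chi|w|^2\lesssim s^{1/2}$ by Cauchy--Schwarz. Hence $E:=\sqrt\chi\,(|w|+|z|)$ satisfies $\int_0^sE\lesssim s^{3/4}$.

By \eqref{eq:chi} and $|\chi_w|\lesssim\sqrt\chi\,|w|$, the linearization of \eqref{eq:ode} for $\hat v=(\hat w,\hat y,\hat z)$ has the form
\[
 \dot{\hat y}=O(E|\hat v|),\qquad\dot{\hat w}=-\chi\hat w+\chi_y\hat z+O(E|\hat v|),\qquad\dot{\hat z}=-\chi\hat z+O(E|\hat v|).
\]
For a constant $a\ge1$ put $\mathcal N^2=|\hat w|^2+|\hat y|^2+a^2\hat z^2$. Then
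\[
 -1-C(a^{-1}+aE)\le\dot{\mathcal N}/\mathcal N\le C(a^{-1}+aE).
\]
Integrate over $[0,s]$ with $a=s^{1/8}$. On $P^+$ the norms $\mathcal N$ and $|\cdot|_1$ differ by a factor of at most $Ca$, and (iii) follows.
\end{proof}

\subsection{Collapsible sets}
Let $\Gamma=\Z^{2n+1}\subset\H$. The quotient $M=\Gamma\backslash\H$ is compact, and $\theta,X_i,Y_i,Z$ descend to it. We write $\dist$ for the distance induced by $d_1$. A \emph{chart} is a map $q\mapsto\Gamma gq$ on $(-\frac12,\frac12)^{2n+1}$, for some $g\in\H$. Charts are injective, and in them $\theta,X_i,Y_i,Z$ have their standard form. A box in $M$ is a box in some chart. We write $Q_\rho=[-\rho,\rho]^{2n+1}$.

A \emph{system} is a finite ordered list of flows $\varphi^1,\varphi^2,\ldots$ on $M$, given by Lemma~\ref{la:flow} for boxes $P_i\subset P_i^+$, together with weights $\omega_i>0$. A \emph{run} from $p\in M$ is a sequence $p_1=p$, $p_{i+1}=\varphi^i_{s_i}(p_i)$, with arbitrary times $s_i\ge0$. A continuous function $u:M\to[0,1]$ is a \emph{profile with error $\eta_0$} for the system if every run from every $p$ satisfies
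\begin{equation}\label{eq:profile}
 u(p)-\eta_0\le\sum_{i:\,p_i\in P_i}\omega_i\le\sum_{i:\,p_i\in P_i^+}\omega_i\le u(p)+\eta_0 .
\end{equation}
The lower bound will guarantee enough contraction, and the upper bound will exclude too much of it. For the rest of this section we fix $\eta>0$.

\begin{definition}
A compact set $B\subset M$ is \emph{collapsible} if some system has a profile $u$ with error less than $\eta$ and $u=1$ on $B$. A finite family of pairwise disjoint boxes $P(D,r,r')$ is \emph{$\eps$-thin} if each of them satisfies $r\le\eps$ and $r'\le\eps r$.
\end{definition}

The empty set is collapsible. Replacing $u$ by $\min\{1,u+c\}$ with a small constant $c>0$, we may assume that $u=1$ near $B$. In particular, \emph{every collapsible set has a collapsible closed neighborhood}.

\begin{lemma}\label{la:add}
Let $B$ be collapsible. If $\eps>0$ is small enough, then the union of $B$ with any $\eps$-thin family of boxes is collapsible.
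\end{lemma}

\begin{proof}
Take a system with a profile $u$ of error $\eta_0<\eta$ and $u=1$ on $B$. Fix an integer $m$ with $\eta_0+3/m<\eta$.

Given an $\eps$-thin family, choose $\sigma>0$ smaller than all radii $r'$. Enlarge each box $P=P(D,r,r')$ by adding $\sigma$ to $r$ and $r'$ and replacing $D$ by its closed $\sigma$-neighborhood. For small $\sigma$ the enlarged boxes are disjoint and lie in their charts. On the enlargement of $P$ let $a(y)$ be the value of $1-u$ at $(w,y,z)=(0,y,0)$, and set
\[
 c=\min\Big\{a(y),\ 1-\sigma^{-1}\max\{\dist(y,D),\,|w|-r,\,|z|-r'\}\Big\}.
\]
Extended by zero, $c$ is a continuous function $M\to[0,1]$.

Inside the enlargement of $P$ the sets
\[
 P^l=\{c\ge l/m\},\qquad P^{l,+}=\{c\ge(l-\tfrac12)/m\},\qquad l=1,\ldots,m,
\]
are boxes as in Lemma~\ref{la:flow}; we discard those $l$ for which $P^l$ is empty. Put the corresponding flows, in the order $l=m,\ldots,1$ and with weights $1/m$, in front of the given system. Do this for every box of the family.

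Consider a run from a point $p$ with $l_0/m\le c(p)<(l_0+1)/m$. It meets at most one enlarged box during the new flows. The flows with $l\ge l_0+2$ fix $p$ and contribute nothing to \eqref{eq:profile}. Each flow with $l\le l_0$ contributes to both sums, because $P^{l+1,+}\subset P^l$. So the new flows contribute $c(p)$ to both sums, up to an error $1/m$.

By Lemma~\ref{la:flow}(ii) each new flow changes $y$ by at most $2\eps$. Hence together they move $p$ by at most $Cm\eps$, with $C=C(n)$. Choose $\eps$ so small that $u$ oscillates by at most $1/m$ over this distance. Then both sums for the new system are within $\eta_0+2/m$ of $u(p)+c(p)$.

Increasing $C$ if necessary, we also have $|a-(1-u)|\le1/m$ on the enlarged boxes. Therefore $u+c\le1+1/m$ on $M$, and $u+c\ge1-1/m$ on the boxes of the family. Thus $\min\{1,u+c+1/m\}$ is a profile with error $\eta_0+3/m$, and it equals $1$ on $B$ and on the boxes.
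\end{proof}

\subsection{Staircases and sawteeth}
The next lemma approximates a coordinate by staircases whose jumps are staggered so that they fit into a thin family.

\begin{lemma}\label{la:stair}
Fix a chart and a small $\eps>0$. Let either $s=y_j$ and $\zeta=(x,t)$, or $s=t$ and $\zeta=x$. There are an $\eps$-thin family of boxes with union $\mathcal P$, and finitely many smooth functions $\chi_l(\zeta)\ge0$ and $\sigma_l(s)$, such that $\sum_l\chi_l=1$ near $Q_{1/3}$ and
\begin{enumerate}
\item[(i)] $|\sigma_l(s)-s|\le\eps$;
\item[(ii)] $\chi_l(\zeta)\,\sigma_l'(s)=0$ on $Q_{1/3}\setminus\mathcal P$ for every $l$;
\item[(iii)] if $s=y_j$, then $\sum_l|\partial_t\chi_l|\,|\sigma_l(s)-s|\le\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e\in\{n,n+1\}$ be the number of components of $\zeta$, and let $\beta>0$ be small. Take a partition of unity $\chi_l(\zeta)=\chi(\zeta/\beta-l)$, $l\in\Z^e$, with $\chi_l$ supported in $\{|\zeta-\beta l|_\infty\le\beta\}$. Keep only the indices with $|\beta l|_\infty\le\frac13+2\beta$.

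All our boxes have $D\subset[-\frac13,\frac13]^n$ and the radii $r'=(n+1)\beta$ and $r=r'/\eps$. Such a box contains the points with $y\in D$ and $|(x,t)-(x_0,t_0)|_\infty\le\beta$. It is contained in $\{|(x,t)-(x_0,t_0)|_\infty\le\varrho\}$, where $\varrho=(n+1)r$.

Fix an integer $\nu>2\varrho/\beta=2(n+1)^2/\eps$, independent of $\beta$. Number the classes of $l$ modulo $\nu\Z^e$ by $c(l)\in\{1,\ldots,\nu^e\}$. For $0<\gamma'<\gamma/2$ let $S_l=\gamma\,(c(l)+\nu^e\Z)$. Let $\sigma_l$ be a smooth nondecreasing function that fixes $S_l$ pointwise and whose derivative is supported in the $\gamma'$-neighborhood of $S_l$. Then $|\sigma_l(s)-s|\le\nu^e\gamma$. For each $l$ and each $s_0\in S_l$ with $|s_0|\le\frac13+\gamma'$ we take one box, as follows.
\begin{itemize}
\item If $s=t$, let $\gamma=3\varrho$ and $\gamma'=\beta$. The center is $(\beta l,s_0)$, and $D=[-\frac13,\frac13]^n$.
\item If $s=y_j$, let $\gamma=\beta^2$ and $\gamma'=\gamma/3$. The center is $\beta l$, and $D$ is the set of $y\in[-\frac13,\frac13]^n$ with $|y_j-s_0|\le\gamma'$.
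\end{itemize}
Then (ii) holds. Boxes with different $s_0$ have disjoint ranges of $s$. Distinct boxes with the same $s_0$ have congruent indices $l$, so they have disjoint ranges of $\zeta$, since $\nu\beta>2\varrho$.

Finally let $\beta\to0$. Then $\varrho$ and $\nu^e\gamma$ tend to zero, and the sum in (iii) is $O(\beta^{-1}\nu^e\beta^2)$. So for small $\beta$ the boxes lie in the chart, the family is $\eps$-thin, and (i) and (iii) hold.
\end{proof}

\begin{proposition}\label{pr:saw}
There are a collapsible set $B\subset M$ and functions $h_0,\ldots,h_n\in C^\infty(M)$ such that, for $1\le i,j\le n$,
\begin{equation}\label{eq:small}
 |Y_jh_0|\le\tfrac14,\qquad|Zh_j|\le\tfrac14\qquad\text{on }M,
\end{equation}
and, for every $p\notin B$ and $p'=p\cdot(0,0,h_j(p))$,
\begin{equation}\label{eq:exact}
 Y_ih_j(p)=\delta_{ij},\qquad Y_ih_0(p')=0,\qquad Zh_0(p')=1 .
\end{equation}
\end{proposition}

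\begin{proof}
We start with $B=\emptyset$ and apply Lemma~\ref{la:stair} finitely many times. Each time we first replace $B$ by a collapsible closed neighborhood $B'$, then choose $\eps$ sufficiently small, and then replace $B'$ by $B'\cup\mathcal P$. By Lemma~\ref{la:add} the set stays collapsible.

\emph{Step 1. A partition of unity.} Choose finitely many charts and smooth functions $f_a\ge0$ with $\sum_af_a=1$, where $f_a$ is supported in the cube $Q_{1/4}$ of the $a$-th chart. For each $a$ in turn, and for $s=y_1,\ldots,y_n,t$ in this order, replace $f=f_a$ by
\[
 \tilde f=\sum_l\chi_l(\zeta)\,f|_{s\to\sigma_l(s)} .
\]
The $\chi_l$ do not depend on $s$, so $\partial_s\tilde f=0$ outside $\mathcal P$ by Lemma~\ref{la:stair}(ii). They do not depend on $y$ either. Hence, if $y_i\ne s$ and $Y_if=0$ outside $B$, then $Y_i\tilde f=0$ outside $B'$, provided that $\eps$ is small.

If all the $\eps$ are small, the supports stay in the interior of $Q_{1/3}$ and $\sum_af_a\ge\frac12$. At the end $\phi_a=f_a/\sum_bf_b$ is a smooth partition of unity with
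\[
 Y_1\phi_a=\cdots=Y_n\phi_a=Z\phi_a=0\qquad\text{outside }B.
\]

\emph{Step 2. The function $h_0$.} Apply Lemma~\ref{la:stair} with $s=t$ in each chart in turn, and set
\[
 h_0=\sum_a\phi_a\sum_l\chi^a_l(x)\,\big(t-\sigma^a_l(t)\big),
\]
each term being written in its own chart. Let $B_0$ be the collapsible set obtained so far. Outside $B_0$ we have $Y_ih_0=0$ and $Zh_0=1$. Everywhere $|Y_jh_0|\le\eps\sum_a|Y_j\phi_a|$, where $\eps$ is the largest parameter used in this step. We make this at most $\frac14$.

\emph{Step 3. The functions $h_j$.} Apply Lemma~\ref{la:stair} with $s=y_j$, for each $j$ and each chart in turn, and set
\[
 h_j=\sum_a\phi_a\sum_l\chi^{a,j}_l(x,t)\,\big(y_j-\sigma^{a,j}_l(y_j)\big).
\]
Outside the final set $B$ we have $Y_ih_j=\delta_{ij}$. With $\eps$ now the largest parameter of this step, $|h_j|\le\eps$ and $|Zh_j|\le\eps+\eps\sum_a|Z\phi_a|$. The set $B$ contains a neighborhood of $B_0$ that was fixed before $\eps$. So for small $\eps$ we have $|Zh_j|\le\frac14$, and $p\notin B$ implies $p'\notin B_0$.
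\end{proof}

\section{H\"older homeomorphisms: Proof of Theorem~\ref{th:homeo}}\label{s:homeo}

\begin{proposition}\label{pr:Phi}
Let $0<\alpha<\alpha_n$. There are $\Lambda>1$ and a diffeomorphism $\Phi$ of $\H$ such that $\sup_pd_c(\Phi(p),p)<\infty$ and, for all tangent vectors $v$,
\begin{equation}\label{eq:Phi}
 2|v|_1\le|D\Phi\,v|_{1/\Lambda}\le\Lambda^{1/\alpha}|v|_1 .
\end{equation}
\end{proposition}

\begin{proof}
Choose $\eta>0$ with
\begin{equation}\label{eq:eta}
 n^2\eta<1,\qquad n+2+n^2\eta<\frac{n+1}{\alpha}.
\end{equation}
Take $B,h_0,\ldots,h_n$ from Proposition~\ref{pr:saw}. Fix a system with a profile $u$ of error less than $\eta$, and $\eps>0$ such that $u=1$ on $\{\dist(\cdot,B)\le(3n+3)\eps\}$. For $1\le j\le n$ choose smooth functions $b_j:M\to[0,1]$ with
\[
 b_j=0\ \text{ on }\{\dist(\cdot,B)\le3j\eps\},\qquad b_j=1\ \text{ on }\{\dist(\cdot,B)\ge(3j+1)\eps\}.
\]
These data are now fixed, and we let $K\to\infty$. All constants and all terms $o(1)$ below are uniform in the point, and the constants do not depend on $K$. Set
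\[
 \Lambda=K^{n+1},\qquad r_j=K^{-j},\qquad\pi_j:\H\to M,\quad\pi_j(p)=\Gamma\delta_{K^j}(p),
\]
and, for $1\le j\le n$,
\[
 \kappa_j=\prod_{1\le i<j}b_j\circ\pi_i,\qquad a_j=\prod_{1\le i<j}(1-u\circ\pi_i).
\]
Note that $\dist(\pi_i(p),\pi_i(q))\le K^id_c(p,q)$. Hence $\kappa_j$ and $a_j$ oscillate by $o(1)$ over distances $O(r_j)$.

\emph{Step 1. The shears.} For $p=(x,y,t)$ define
\begin{align*}
 G_j''(p)&=\big(x,\ y,\ t+r_j^2\,\kappa_j(p)\,h_j(\pi_jp)\big),\\
 G_j'(p)&=\big(x,\ y-r_j\,\kappa_j(p)\,h_0(\pi_jp)\,e_j,\ t\big),
\end{align*}
where $e_j$ is the $j$-th unit vector. After conjugation with $\delta_{K^j}$, each of these maps has the form $p\mapsto p\exp(g(p)W)$ with $W=Z$ or $W=Y_j$. Here $g$ and its left-invariant first derivatives are bounded. The derivatives of $\kappa_j$ contribute $O(1/K)$, so $|Wg|\le\frac12$ by \eqref{eq:small}.

Such a map is a diffeomorphism on each line in direction $W$, and hence on $\H$. In the left-invariant frame its differential is $\operatorname{Ad}_{\exp(-gW)}(I+W\otimes dg)$, which is bounded and has determinant $1+Wg\ge\frac12$. Therefore $\Psi_j=(G_j'\circ G_j'')^{-1}$ is a diffeomorphism with
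\begin{equation}\label{eq:Psi}
 d_c(\Psi_j(p),p)\lesssim r_j,\qquad|D\Psi_j\,v|_{r_j}\asymp|v|_{r_j}.
\end{equation}

Suppose that $\pi_j(p)\notin B$ and that $\kappa_j=1$ near $p$ and near $G_j''(p)$. By \eqref{eq:exact},
\[
 DG_j''\,Y_i=Y_i+\delta_{ij}r_jZ\quad\text{at }p,\qquad DG_j'\,Y_i=Y_i,\quad DG_j'\,Z=Z-K^jY_j\quad\text{at }G_j''(p).
\]
So at the point $\Psi_j^{-1}(p)$ we have
\begin{equation}\label{eq:good}
 D\Psi_j\,Z=K^jY_j,\qquad D\Psi_j\,Y_i=Y_i\quad\text{for }i\ne j.
\end{equation}

\emph{Step 2. Following a vector through the shears.} Fix $p_0\in\H$ and a vector $v_0$ at $p_0$ with $|v_0|_1=1$. Set $p_j=\Psi_j(p_{j-1})$, $v_j=D\Psi_j\,v_{j-1}$ and $q=p_n$. By \eqref{eq:scales} and \eqref{eq:Psi},
\begin{equation}\label{eq:lower}
 |v_n|_{r_{n+1}}\gtrsim K^{n+1}.
\end{equation}
Let $\Delta_i=\dist(\pi_iq,B)$. Let $m$ be the smallest $j\le n$ with $\min_{i\le j}\Delta_i<(3j+2)\eps$, and let $m=n+1$ if there is none. We have $d_c(p_j,q)\lesssim r_{j+1}$, and both $p_{j-1}$ and $G_j''(p_j)$ are within $O(r_j)$ of $q$. For large $K$ this has two consequences.
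\begin{itemize}
\item If $j<m$, then $\pi_j(p_j)\notin B$, and $\kappa_j=1$ within distance $O(r_j)$ of $q$. So \eqref{eq:good} holds at $p_{j-1}$.
\item If $j>m$, then $\Delta_i<(3j-1)\eps$ for some $i<j$. So $\kappa_j=0$ within distance $O(r_j)$ of $q$, and $v_j=v_{j-1}$.
\end{itemize}
We claim that for $0\le j<m$
\begin{equation}\label{eq:induction}
 v_j=\sum_{1\le i\le j}c_iY_i+\tilde v_j,\qquad|c_i|\lesssim K,\qquad|\tilde v_j|_{r_j}\lesssim K^j .
\end{equation}
This is clear for $j=0$. If it holds for $j-1$, then $|\tilde v_{j-1}^h|\lesssim1$ and $|\theta(\tilde v_{j-1})|\lesssim K^{1-j}$. By \eqref{eq:good} and \eqref{eq:Psi} it holds for $j$, with $c_j=K^j\theta(\tilde v_{j-1})$ and $\tilde v_j=D\Psi_j\,\tilde v_{j-1}^h$.

From \eqref{eq:induction} and \eqref{eq:scales} we get $|v_{m-1}|_{r_m}\lesssim K^{m+1}$. If $m\le n$, then $\Psi_m$ preserves this bound and $v_n=v_m$. So in all cases
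\begin{equation}\label{eq:upper}
 |v_n|_{r_m}\lesssim K^{m+1}.
\end{equation}

\emph{Step 3. The collapses.} Let $\varphi^i$ be a flow of the system. The set $\pi_j^{-1}(P_i^+)$ is a locally finite disjoint union of copies of $P_i^+$, each of $d_c$-diameter $O(r_j)$. In each copy choose a point $\bar p$, and run the lift of $\varphi^i$ on that copy for the time
\[
 n\,\omega_i\,a_j(\bar p)\log K.
\]
Composing these maps in the order of the system gives a diffeomorphism $R_j$ of $\H$. It preserves $\ker\theta$ and moves points by $O(r_j)$. We set
\[
 R=R_1\circ\cdots\circ R_n,\qquad\Phi=R\circ\Psi_n\circ\cdots\circ\Psi_1 .
\]
Then $\Phi$ is a diffeomorphism at bounded distance from the identity.

Follow the point $q$ through $R$. The map $R_j$ is applied at a point $q_j$ with $d_c(q_j,q)\lesssim r_{j+1}$. Its successive images project under $\pi_j$ to a run from $\pi_j(q_j)$. We have $u(\pi_jq_j)=u(\pi_jq)+o(1)$, and $a_j(\bar p)=a_j(q)+o(1)$ for every copy that is met.

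Put $u_j=a_j(q)\,u(\pi_jq)$. The number of flows is fixed and all times are $O(\log K)$, so the factors $e^{C(1+s)^{7/8}}$ in Lemma~\ref{la:flow} amount to $K^{o(1)}$. Thus \eqref{eq:profile} and Lemma~\ref{la:flow} give, for all vectors $v$ at $q_j$,
\begin{gather}
 K^{-nu_j-n\eta-o(1)}|v|_r\le|DR_j\,v|_r\le K^{o(1)}|v|_r\qquad\text{for }r\le r_j,\label{eq:R1}\\
 |\theta(DR_j\,v)|\le K^{-nu_j+n\eta+o(1)}|\theta(v)|.\label{eq:R2}
\end{gather}
In \eqref{eq:R1} we passed from $r_j$ to smaller $r$ by applying \eqref{eq:finer} to $DR_j$ and to its inverse. In \eqref{eq:R2} we used Lemma~\ref{la:flow}(i) for the flows that are applied at a point of a copy of $P_i$; the other flows multiply $\theta$ by at most $K^{o(1)}$. Finally, the sum of the $u_j$ telescopes:
\begin{equation}\label{eq:telescope}
 \sum_{j=1}^nu_j=1-\prod_{j=1}^n\big(1-u(\pi_jq)\big)\le1 .
\end{equation}

\emph{Step 4. Conclusion.} By \eqref{eq:lower}, \eqref{eq:R1} and \eqref{eq:telescope},
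\[
 |D\Phi\,v_0|_{1/\Lambda}\ge K^{1-n^2\eta-o(1)} .
\]
If $m=n+1$, then \eqref{eq:upper} and \eqref{eq:R1} give $|D\Phi\,v_0|_{1/\Lambda}\le K^{n+2+o(1)}$.

Now let $m\le n$. For some $i\le m$ we have $\Delta_i<(3n+2)\eps$, so $u\circ\pi_i=1$ within distance $O(r_{m+1})$ of $q$. Hence equality holds in \eqref{eq:telescope}. Moreover, for $j>m$ the function $a_j$ vanishes on all copies near $q$, so $R_j$ is the identity near $q$. We may therefore use \eqref{eq:R1} with $r=r_m$, and \eqref{eq:upper} yields
\[
 |(DR\,v_n)^h|\le K^{1+o(1)} .
\]
Also $|\theta(v_n)|\lesssim K^{1-m}\le1$ by \eqref{eq:upper}, so \eqref{eq:R2} yields
\[
 |\theta(DR\,v_n)|\le K^{-n+n^2\eta+o(1)} .
\]
Together these give $|D\Phi\,v_0|_{1/\Lambda}\le K^{n+2+n^2\eta+o(1)}$. By \eqref{eq:eta}, the estimate \eqref{eq:Phi} holds once $K$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:homeo}]
Let $T=\delta_\Lambda\circ\Phi$ and $L=\Lambda^{1/\alpha}$. Since $T$ is a diffeomorphism, \eqref{eq:Phi} gives
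\begin{equation}\label{eq:T}
 2\,d_1(p,q)\le d_1(Tp,Tq)\le L\,d_1(p,q).
\end{equation}
We have
\[
 d_c\big(\delta_\Lambda^{-i-1}T^{i+1}p,\ \delta_\Lambda^{-i}T^ip\big)=\Lambda^{-i}d_c\big(\Phi(T^ip),T^ip\big)\lesssim\Lambda^{-i}.
\]
So $\delta_\Lambda^{-i}\circ T^i$ converges uniformly to a continuous map $\Theta$ with
\begin{equation}\label{eq:conj}
 \Theta\circ T=\delta_\Lambda\circ\Theta,\qquad d_c(\Theta(p),p)\lesssim1 .
\end{equation}

If $L^{-i-1}<d_1(p,q)\le L^{-i}$ with $i\ge0$, then $d_1(T^ip,T^iq)\le1$. By \eqref{eq:conj} and \eqref{eq:scales},
\begin{equation}\label{eq:holder}
 d_c(\Theta p,\Theta q)=\Lambda^{-i}d_c(\Theta T^ip,\Theta T^iq)\lesssim\Lambda^{-i}\lesssim d_1(p,q)^\alpha .
\end{equation}
Since $d_1$ is locally comparable to the Euclidean distance, $\Theta\in C^\alpha_{\loc}(\R^{2n+1},\H)$.

If $\Theta p=\Theta q$, then $d_1(T^ip,T^iq)$ is bounded in $i$ by \eqref{eq:conj}, so $p=q$ by \eqref{eq:T}. Thus $\Theta$ is injective, and it is open by invariance of domain. It is proper by \eqref{eq:conj}, so its image is also closed. Hence $\Theta$ is a homeomorphism onto $\H$.
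\end{proof}

\section{Extension and approximation: Proof of Theorems~\ref{th:pfaff} and~\ref{th:ext}}\label{s:ext}

Fix $\alpha<\alpha_n$ and let $\Phi$, $\Lambda$, $\Theta$ be as in Section~\ref{s:homeo}. Put $\Phi_r=\delta_r\circ\Phi\circ\delta_{1/r}$ and $\Theta_r=\delta_r\circ\Theta\circ\delta_{1/r}$. By \eqref{eq:conj} and \eqref{eq:holder},
\begin{gather}
 \Theta_r=\Theta_{r/\Lambda}\circ\Phi_r,\qquad d_c(\Phi_r(p),p)+d_c(\Theta_r(p),p)\lesssim r,\label{eq:Thetar1}\\
 d_c(\Theta_r(p),\Theta_r(q))\lesssim r\,d_r(p,q)^\alpha\qquad\text{whenever }d_r(p,q)\lesssim1 .\label{eq:Thetar2}
\end{gather}

\begin{proposition}\label{pr:ext}
Let $A\subset\R^k$ be closed and nonempty, let $f:A\to\H$ satisfy $[f]_\alpha\le1$, and let $0<\eps\le1$. Then $f$ has an extension $F:\R^k\to\H$ with $[F]_\alpha\le C(n,k,\alpha,\eps)$. Moreover, $F(\xi)$ lies within $d_c$-distance $C(n,k,\alpha)\,\eps\dist(\xi,A)^\alpha$ of the convex hull of $f(A)$.
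\end{proposition}

\begin{proof}
Write $\ell=\dist(\cdot,A)$. On $\R^k\setminus A$ let $f_0=\sum_i\psi_if(a_i)$ be the Whitney extension \cite[Chapter VI]{Stein}. That is, $\{\psi_i\}$ is a Whitney partition of unity and $a_i\in A$ is a point closest to the support of $\psi_i$. By Lemma~\ref{la:average},
\[
 |Df_0|_{\ell^\alpha}\lesssim\ell^{-1},\qquad d_c(f_0(\xi),f(a))\lesssim|\xi-a|^\alpha\quad\text{for }a\in A.
\]
For each integer power $r$ of $\Lambda$ define
\[
 s_r=\min\Big\{1,\ \Big(\frac{\Lambda\eps\ell^\alpha/r-1}{\Lambda-1}\Big)_+\Big\},\qquad g_r=(1-s_r)f_0+s_r\,\Phi_r\circ f_0 .
\]
Set $F=f$ on $A$, and $F=\Theta_{r/\Lambda}\circ g_r$ on the shell $\{r/\Lambda\le\eps\ell^\alpha\le r\}$. By \eqref{eq:Thetar1}, the two definitions on $\{\eps\ell^\alpha=r\}$ both give $\Theta_r\circ f_0$. Also $d_c(F,f_0)\lesssim\eps\ell^\alpha$, with a constant independent of $\eps$. This proves the last assertion. From now on the constants may depend on $\eps$.

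Fix $\xi\notin A$. The ball of radius $\ell(\xi)/2$ around $\xi$ meets a bounded number of shells, all with $r\asymp\ell(\xi)^\alpha$. For each such $r$, Lemma~\ref{la:average} and \eqref{eq:Phi} give $|Dg_r|_{r/\Lambda}\lesssim\ell(\xi)^{-1}$ almost everywhere on the whole ball. By \eqref{eq:Thetar2}, the map $\Theta_{r/\Lambda}\circ g_r$ has H\"older seminorm $\lesssim r\,\ell(\xi)^{-\alpha}\lesssim1$ there.

Now follow a segment in this ball, passing each time to its last point in the current shell. After a bounded number of steps we obtain
\[
 d_c(F(\xi),F(\xi'))\lesssim|\xi-\xi'|^\alpha\qquad\text{for }|\xi-\xi'|\le\ell(\xi)/2 .
\]
For all other pairs, compare both values with $f(a)$, where $a\in A$ is closest to $\xi$.
\end{proof}

For the negative statements we use the standard Legendrian sphere
\begin{equation}\label{eq:legendrian}
 \partial\B^{n+1}\ni(\xi_0,\xi')\longmapsto(x,y,t)=\big(\xi',\ \xi_0\xi',\ -\tfrac13\xi_0^3\big).
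\end{equation}
This map is smooth and injective and pulls $\theta$ back to zero. In particular it is Lipschitz as a map into $\H$.

\begin{proof}[Proof of Theorem~\ref{th:ext}]
Extend $f$ to the closure of $A$, normalize $[f]_\alpha$ by a dilation, and apply Proposition~\ref{pr:ext} with $\eps=1$. If $k>n$ and $\alpha\ge\alpha_n$, then the map \eqref{eq:legendrian} on $A=\partial\B^{n+1}\subset\R^k$ has no $C^\alpha$-extension, by Theorem~\ref{th:critical}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pfaff}]
We work in the cube $V$ and the coordinates of \eqref{eq:normal}.

(a) The component $f'$ is smooth and horizontal, hence Lipschitz into $\H$. Extend it by Proposition~\ref{pr:ext}, after normalizing by a dilation, and extend $f''$ conically. The convex hull of the image of $f$ is a compact subset of $V$. So for small $\eps$ the extension maps $\overline{\B^k}$ into $V$. It satisfies $F^*\lambda=0$ by Lemma~\ref{la:horizontal}.

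(b) For small $r$ let $F=(\Theta_r\circ F_0',F_0'')$. This map takes values in $V$, it is injective if $F_0$ is, and $F^*\lambda=0$ by Lemma~\ref{la:horizontal}. We have $d_r(F_0'(\xi),F_0'(\xi'))\lesssim r^{-2}|\xi-\xi'|$. So \eqref{eq:Thetar1} and \eqref{eq:Thetar2} give $|F-F_0|\lesssim r$ and
\[
 |(F-F_0)(\xi)-(F-F_0)(\xi')|\lesssim r\min\big\{1,\ (r^{-2}|\xi-\xi'|)^\alpha\big\}\le r^{1-2\beta}|\xi-\xi'|^\beta .
\]
Hence $F\to F_0$ in $C^\beta$ as $r\to0$.

Finally let $k=n+1$ and $\alpha\ge\alpha_n$. By Lemma~\ref{la:horizontal}, Theorem~\ref{th:critical} applies to $F'$ for every solution $F\in C^\alpha(\overline{\B^k},V)$. So (a) fails when $f'$ is a small dilate of \eqref{eq:legendrian} and $f''=0$. For (b), let $F_0'$ be a small injective linear map with a linear left inverse $G$. If $F$ is uniformly close to $F_0$, then $\deg(G\circ F',\B^{n+1},0)=1$, so $F$ is not a solution.
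\end{proof}

\section{The critical exponent: Proof of Theorem~\ref{th:critical}}\label{s:critical}

In this section $\alpha=\alpha_n$, so that $(n+2)\alpha=n+1$. We abbreviate $dx=dx_1\wedge\cdots\wedge dx_n$.

\subsection{Bounded Jacobians}
Let $\Omega\subset\R^{n+1}$ be open and $F\in C^\alpha_{\loc}(\Omega,\H)$. A \emph{regularization} of $F$ is a family of smooth maps $F_\eps$ that satisfies \eqref{eq:moll} locally. For smooth forms $\omega$ and $\gamma$ of degrees $n$ and $n-1$ we then have, locally,
\begin{equation}\label{eq:bounded}
 |F_\eps^*(\theta\wedge\omega)|\lesssim\eps^{2\alpha-1+n(\alpha-1)}=1,\qquad|F_\eps^*(\theta\wedge\gamma)|\lesssim\eps^{1-\alpha}.
\end{equation}

Let $\mathcal W$ be the space of constant-coefficient $n$-forms $\omega$ in the variables $(x,y)$ with $d\theta\wedge\omega=0$. For $\omega\in\mathcal W$ the form $\theta\wedge\omega$ is closed and left-invariant. Let $F_\eps$ and $\tilde F_{\eps'}$ be members of two regularizations, with $\eps/2\le\eps'\le\eps$, and put $H(s,\cdot)=(1-s)F_\eps+s\tilde F_{\eps'}$. Lemma~\ref{la:average} gives $|\partial_sH|_{\eps^\alpha}\lesssim1$ and $|D_\xi H|_{\eps^\alpha}\lesssim\eps^{-1}$. Therefore
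\begin{equation}\label{eq:homotopy}
 |\iota_{\partial_s}H^*(\theta\wedge\omega)|\lesssim\eps^{(n+2)\alpha-n}=\eps .
\end{equation}
By the homotopy formula and summation over dyadic scales, $F_\eps^*(\theta\wedge\omega)$ converges in distributions at the rate $O(\eps)$, and the limit does not depend on the regularization. By \eqref{eq:bounded} the limit is a function $J_\omega\in L^\infty_{\loc}(\Omega)$, where we identify top-degree forms with functions. For every continuous $g$,
\begin{equation}\label{eq:weak}
 F_\eps^*(g\,\theta\wedge\omega)\rightharpoonup g(F)\,J_\omega\qquad\text{weakly-$*$ in }L^\infty_{\loc}.
\end{equation}

For mollifications, the rate of convergence depends only on the H\"older constant and the test function. Hence $J_\omega$ is weakly continuous under locally uniform convergence of maps with bounded H\"older constants. The rescaled maps
\[
 F^\rho(\xi)=\delta_{\rho^{-\alpha}}\big(F(\xi_0)^{-1}F(\xi_0+\rho\xi)\big)
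\]
have bounded H\"older constants, and their Jacobians are $J_\omega(\xi_0+\rho\xi)$. A locally uniform subsequential limit of $F^\rho$ as $\rho\to0$ is called a \emph{blow-up} at $\xi_0$. Blow-ups exist by Arzel\`a--Ascoli and belong to $C^\alpha(\R^{n+1},\H)$. If $\xi_0$ is a Lebesgue point of all $J_\omega$, then a blow-up has the constant Jacobians $J_\omega(\xi_0)$.

\begin{proposition}\label{pr:zero}
For every $F\in C^{\alpha_n}_{\loc}(\Omega,\H)$ and every $\omega\in\mathcal W$ we have $J_\omega=0$ almost everywhere.
\end{proposition}

\begin{proof}
Suppose not. After a blow-up we may assume that $F\in C^\alpha(\R^{n+1},\H)$ and that the $J_\omega$ are constant and not all zero.

\emph{Step 1. Normalization.} A linear symplectic map $S$ of $\R^{2n}$ lifts to an automorphism of $\H$ that preserves $\theta$ and commutes with dilations. Composition with this automorphism takes regularizations to regularizations and replaces $J_\omega$ by $J_{S^*\omega}$. The space $\mathcal W$ is an irreducible representation of the symplectic group \cite[Theorem 17.5]{FH}, so it is spanned by the orbit of $dx$. After such a composition, and possibly a reflection of the domain, we have
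\[
 J:=J_{dx}>0 .
\]
For $e\in\R^n$ put $y_e=e\cdot y$ and $\omega_e=dy_e\wedge\iota_edx\in\mathcal W$. For a symmetric matrix $A$, the automorphism
\begin{equation}\label{eq:shear}
 (x,y,t)\mapsto(x,\ y-Ax,\ t-\tfrac12x\cdot Ax)
\end{equation}
preserves $J$ and subtracts $(e\cdot Ae)J$ from $J_{\omega_e}$. Since $J_{\omega_e}$ is a quadratic form in $e$, we may assume that $J_{\omega_e}=0$ for all $e$.

\emph{Step 2. A piece of the image is a graph.} Let $f=(t,x)\circ F:\R^{n+1}\to\R^{n+1}$, and define $f_\eps$ in the same way. Then $\det Df_\eps=F_\eps^*(\theta\wedge dx)$. By \eqref{eq:ballbox}, $f$ maps a cube of side $\eps$ into a set of measure $\lesssim\eps^{(n+2)\alpha}=\eps^{n+1}$. So $f$ maps hyperplanes to null sets.

Let $U$ be bounded and open, and let $g\in C_c(\R^{n+1}\setminus f(\partial U))$. The change of variables formula for $f_\eps$ and \eqref{eq:weak} give
\begin{equation}\label{eq:degree}
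 J\int_Ug(f(\xi))\,d\xi=\int g(\zeta)\deg(f,U,\zeta)\,d\zeta .
\end{equation}
Hence $\deg(f,U,\zeta)>0$ whenever $\zeta\in f(U)\setminus f(\partial U)$.

Such pairs $(U,\zeta)$ exist. Indeed, let $U$ be a cube. The area formula for the homotopy on $[0,1]\times\partial U$ and \eqref{eq:homotopy} give
\[
 \|\deg(f_\eps,U,\cdot)-\deg(f_{\eps/2},U,\cdot)\|_{L^1}\lesssim\eps .
\]
Along dyadic $\eps$ the degrees therefore converge in $L^1$. They converge pointwise to $\deg(f,U,\cdot)$ outside the null set $f(\partial U)$. Thus $\int\deg(f,U,\zeta)\,d\zeta=J|U|>0$.

Choose a pair $(U,\zeta_0)$ whose degree $m$ is positive and minimal. Let $W$ be a ball around $\zeta_0$ that does not meet $f(\partial U)$, and let $U'=U\cap f^{-1}(W)$. Then $f(U')=W$. Almost every $\zeta\in W$ avoids the images of all hyperplanes $\{\xi_i=c\}$ with $c$ rational. Such a $\zeta$ has exactly one preimage in $U$. Otherwise one of these hyperplanes would split $U$ into two open sets of positive degree at $\zeta$, contradicting the minimality of $m$.

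Let $\phi(\zeta)\in\R^n$ be the value of $y\circ F$ at this preimage. The function $\phi$ is bounded. By compactness it is continuous on the set where it is defined, so it is measurable. By \eqref{eq:degree}, $f$ pushes Lebesgue measure on $U'$ forward to $m/J$ times Lebesgue measure on $W$. In particular,
\begin{equation}\label{eq:graph}
 y\circ F=\phi\circ f\qquad\text{almost everywhere in }U'.
\end{equation}

\emph{Step 3. The graph is differentiable almost everywhere.} Fix a unit vector $e\in\R^n$. Write $\phi_e=e\cdot\phi$ and $\partial_e=e\cdot\nabla_x$. Let $\psi\in C_c^\infty(W)$, and let $g,q\in C^\infty(\R)$ satisfy $q'(v)=vg'(v)$. The $n$-form
\[
 \gamma=\psi(t,x)\big(g(y_e)\,dt\wedge\iota_edx-q(y_e)\,dx\big)
\]
satisfies
\[
 d\gamma=-\big(g(y_e)\,\partial_e\psi+q(y_e)\,\partial_t\psi\big)\,\theta\wedge dx-\psi\,g'(y_e)\,\theta\wedge\omega_e .
\]
For small $\eps$ the form $F_\eps^*\gamma$ vanishes near $\partial U$, so $\int_UF_\eps^*d\gamma=0$. Let $\eps\to0$ and use \eqref{eq:weak}, $J_{\omega_e}=0$ and \eqref{eq:graph}. We obtain
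\begin{equation}\label{eq:burgers}
 \partial_e\,g(\phi_e)+\partial_t\,q(\phi_e)=0\qquad\text{in }\mathcal D'(W).
\end{equation}

Let $g$ tend boundedly to the indicator function of $(v,\infty)$, with $q$ tending to $v$ times that function. Then \eqref{eq:burgers} says that the set $E_v=\{\phi_e>v\}$ is, up to null sets, invariant in $W$ under the flow of $\partial_e+v\partial_t$. For $v<v'$ we have $E_{v'}\subset E_v$. So we may flow a point of $E_{v'}$ for time $s$ along $\partial_e+v'\partial_t$, and then for time $-s$ along $\partial_e+v\partial_t$. The result lies in $E_v$, and the net effect is to add $s(v'-v)$ to $t$.

Only bounded $v,v'$ matter. Hence on a given compact subset of $W$ this argument applies for $|s|\le s_0$, with some $s_0>0$. For small $h$ take $v'-v=|h|/s_0$ and let $v'$ run through the rationals. This gives
\[
 \phi_e(t+h,x)\ge\phi_e(t,x)-|h|/s_0\qquad\text{almost everywhere on that subset.}
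\]
As $h$ may have either sign, $\partial_t\phi\in L^\infty_{\loc}(W)$.

With $g(v)=v$, equation \eqref{eq:burgers} now gives $\partial_e\phi_e=-\phi_e\partial_t\phi_e\in L^\infty_{\loc}$. By polarization, $\partial_i\phi_j+\partial_j\phi_i\in L^\infty_{\loc}$ for all $i,j$. Consequently
\[
 \Delta_{t,x}\phi_i=\partial_t(\partial_t\phi_i)+\sum_j\Big(\partial_j(\partial_j\phi_i+\partial_i\phi_j)-\partial_i(\partial_j\phi_j)\Big)
\]
is the divergence of a locally bounded field. By the Calder\'on--Zygmund estimates, $\phi\in W^{1,p}_{\loc}(W)$ for all $p<\infty$. So $\phi$ has a continuous representative that is differentiable almost everywhere. For this representative \eqref{eq:graph} holds everywhere in $U'$.

\emph{Step 4. The second blow-up.} Choose $\xi_0\in U'$ such that $\phi$ is differentiable at $f(\xi_0)$. Over distances $O(\rho)$ from $\xi_0$, the increments of the components of $F$ satisfy
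\[
 \Delta x=O(\rho^\alpha),\qquad\Delta t=y(F(\xi_0))\cdot\Delta x+O(\rho^{2\alpha}),
\]
by \eqref{eq:ballbox}. By \eqref{eq:graph}, $\Delta y=A\,\Delta x+o(\rho^\alpha)$ for a fixed matrix $A$. So a blow-up at $\xi_0$, again denoted by $F$, takes values in the linear subspace $\Sigma=\{y=Ax\}$. It still has $J_{dx}=J>0$. After composing with a map \eqref{eq:shear}, we may assume that $A$ is antisymmetric. The mollifications $F_\eps$ also take values in $\Sigma$.

If $A=0$, then $t\circ F$ is H\"older continuous with exponent $2\alpha>1$ by \eqref{eq:ballbox}. So it is constant, and $J=0$.

If $A\ne0$, then $n\ge2$ and $d\theta|_\Sigma=\sum_{i,j}A_{ij}\,dx_i\wedge dx_j\ne0$. Hence $dx=d\theta\wedge\mu$ on $\Sigma$ for a constant $(n-2)$-form $\mu$. Thus, on $\Sigma$,
\[
 \theta\wedge dx=dt\wedge d\theta\wedge\mu=-d(dt\wedge\theta\wedge\mu).
\]
By \eqref{eq:bounded}, $F_\eps^*(dt\wedge\theta\wedge\mu)\to0$ locally uniformly, and again $J=0$.

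Both cases contradict $J>0$.
\end{proof}

\subsection{Vanishing of the degree}

\begin{proof}[Proof of Theorem~\ref{th:critical}]
Let $\kappa$ be a closed smooth $(n+1)$-form on $\H$. By the Lefschetz lemma \cite[Lemma 2.6]{S26}, every smooth $(n+1)$-form on $\H$ can be written as $\theta\wedge\kappa_1+d\theta\wedge\gamma$ with smooth $\kappa_1$ and $\gamma$. Hence
\[
 \kappa=\theta\wedge\omega+d(\theta\wedge\gamma),
\]
where we may assume that $\omega$ involves only the differentials $dx_i$ and $dy_i$. Restricting the equation $d\kappa=0$ to $\ker\theta$ gives $d\theta\wedge\omega=0$. So $\omega$ is a combination of elements of $\mathcal W$ with smooth coefficients. By \eqref{eq:bounded}, \eqref{eq:weak} and Proposition~\ref{pr:zero},
\begin{equation}\label{eq:closed}
 F_\eps^*\kappa\to0\qquad\text{in }\mathcal D'(\B^{n+1}).
\end{equation}

By the stability of the degree we may assume that $G$ is smooth. Let $\tau$ be a smooth $(n+1)$-form on $\R^{n+1}$ with integral one, supported in a small ball around $\zeta$. Choose a slightly smaller ball $\B'\Subset\B^{n+1}$ such that $G\circ F$ avoids the support of $\tau$ outside $\B'$. For small $\eps$ the forms $(G\circ F_\eps)^*\tau$ on $\B'$ are supported in a fixed compact subset of $\B'$, and
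\[
 \deg(G\circ F,\B^{n+1},\zeta)=\int_{\B'}F_\eps^*(G^*\tau).
\]
The form $G^*\tau$ is closed, so the right-hand side tends to zero by \eqref{eq:closed}.

Finally, suppose that $F$ is injective on $\partial\B^{n+1}$. By Tietze's theorem the inverse of this restriction extends to a continuous map $G:\H\to\R^{n+1}$. Then $G\circ F$ is the identity on the sphere and has degree one at the origin, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASV} L. Ambrosio, F. Serra Cassano, D. Vittone, \emph{Intrinsic regular hypersurfaces in Heisenberg groups}, J. Geom. Anal. 16 (2006).

\bibitem{BKP} Z. Balogh, A. Kozhevnikov, P. Pansu, \emph{H\"older maps from Euclidean spaces to Carnot groups}, arXiv:2508.16180.

\bibitem{BCGGG} R. Bryant, S.-S. Chern, R. Gardner, H. Goldschmidt, P. Griffiths, \emph{Exterior differential systems}, Springer, 1991.

\bibitem{FSSC} B. Franchi, R. Serapioni, F. Serra Cassano, \emph{Rectifiability and perimeter in the Heisenberg group}, Math. Ann. 321 (2001).

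\bibitem{FH} W. Fulton, J. Harris, \emph{Representation theory: a first course}, Springer, 1991.

\bibitem{Giroux} E. Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991).

\bibitem{Gromov86} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Gromov96} M. Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, in: Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996, 79--323.

\bibitem{HMS} P. Haj\l asz, J. Mirra, A. Schikorra, \emph{H\"older continuous mappings, differential forms and the Heisenberg groups}, arXiv:2503.11506.

\bibitem{HS} P. Haj\l asz, A. Schikorra, \emph{On the Gromov non-embedding theorem}, arXiv:2303.12960.

\bibitem{LZ} E. Le Donne, R. Z\"ust, \emph{Some properties of H\"older surfaces in the Heisenberg group}, Illinois J. Math. 57 (2013).

\bibitem{LPT} P.-L. Lions, B. Perthame, E. Tadmor, \emph{A kinetic formulation of multidimensional scalar conservation laws and related equations}, J. Amer. Math. Soc. 7 (1994).

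\bibitem{Ostrand} P. Ostrand, \emph{Dimension of metric spaces and Hilbert's problem 13}, Bull. Amer. Math. Soc. 71 (1965).

\bibitem{RS} C. Rourke, B. Sanderson, \emph{The compression theorem I}, Geom. Topol. 5 (2001).

\bibitem{Rumin} M. Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. 39 (1994).

\bibitem{S26} A. Schikorra, \emph{H\"older maps under Pfaffian constraints}, arXiv:2607.03667.

\bibitem{Shub} M. Shub, \emph{Endomorphisms of compact differentiable manifolds}, Amer. J. Math. 91 (1969).

\bibitem{Stein} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{WY} S. Wenger, R. Young, \emph{Constructing H\"older maps to Carnot groups}, arXiv:1810.02700.

\bibitem{Young} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936).

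\bibitem{Zust15} R. Z\"ust, \emph{Some results on maps that factor through a tree}, Anal. Geom. Metr. Spaces 3 (2015), 73--92.

\end{thebibliography}

\end{document}
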